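\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\newcommand{\reals}{\mathbf R}
\newcommand{\symm}{\mathbf S}
\newcommand{\Tr}{\mathop{\bf Tr}}
\newcommand{\E}{\mathop{\bf E}}
\newcommand{\size}{\mathop{\bf size}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Subsampling Semidefinite Programs at the Rate of Matrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Subsampling solves an $m\times n$ matrix game to precision $\eps$ in time $\tO((m+n)/\eps^2)$. We obtain the corresponding bounds for semidefinite programs with $m$ constraints of dimension $n$. Our algorithm runs in time $\tO((m+S)/\eps^2)$ on matrices of unit Frobenius norm with at most $S\geq n$ coefficients each, and in time $\tO((m+n)n/\eps^2)$ on dense matrices of unit spectral norm. Both bounds are optimal up to logarithmic factors. On matrices of unit spectral norm with $s$ coefficients per row, the time is $\tO(ms/\eps^2+ns/\eps^3)$. This lowers the best known exponent from $4.5$ to $3$ and is optimal when $m\geq n/\eps$. The algorithm returns an explicit matrix solution of rank $\tO(1/\eps)$.
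\end{abstract}

\section{Introduction}
A matrix game with bounded coefficients can be solved after reading only $\tO(\eps^{-2})$ of its rows and columns, in time proportional to the amount of data read \cite{GK95,NJLS09}. The same is true of linear classification \cite{CHW12}. This phenomenon led d'Aspremont \cite{dA11} to develop subsampling methods for semidefinite programming. It has remained open whether they can be as efficient there as they are for games.

We study the problem
\begin{equation}\label{eq:prob}
\min_{y\in\Delta_m}\ f(y)\equiv\lambda_{\max}\Big(\sum_{j=1}^m y_jA_j\Big)-b^Ty,
\end{equation}
where $\Delta_m$ is the probability simplex, $b\in\reals^m$, and the matrices $A_j\in\symm_n$ satisfy $\|A_j\|_2\leq1$. Its dual is
\begin{equation}\label{eq:dual}
\max_{X\succeq0,\ \Tr X=1}\ g(X)\equiv\min_j\,\{\Tr(A_jX)-b_j\}.
\end{equation}
We write $v^*$ for the common optimal value and call a feasible pair with $f(y)-g(X)\leq\eps$ an \emph{$\eps$-solution}. Each $A_j$ is stored as sorted row lists, with at most $s\ge1$ coefficients per row and at most $S$ in total, where $S\geq n$. We set
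\[
F=\max\{1,\max_j\|A_j\|_F\},\qquad r=\min\{s,F^2\}.
\]
The quantity $F^2\le n$ plays the role of a numerical rank. The algorithm is given $s,S,F$, or upper bounds on them.

The first-order methods in \cite{BBN13,CDST19} sketch the matrix exponential, but read every constraint at each iteration. Garber and Hazan \cite{GH16} gave a sublinear time algorithm for small $F$. Brand\~ao, Dalzell, Gily\'en and Vasconcelos \cite{BDGV26} recently removed the dependence on $F$, with running time
\[
\tO\big(ms/\eps^2+ns\min\{\eps^{-2},m,n/s\}/\eps^{2.5}\big).
\]
Both algorithms lose in the same place. They run $\eps^{-2}$ iterations, each making $\eps^{-1/2}$ products with a sum of up to $\eps^{-2}$ input matrices. This costs $S/\eps^{4.5}$, whereas reading these matrices costs only $S/\eps^2$.

Our main result (Theorem~\ref{th:main}) is an algorithm which finds an $\eps$-solution in time
\begin{equation}\label{eq:main}
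\tO\left(\frac{mr+S+K}{\eps^2}\right),\qquad K=F\sqrt S\,\min\left\{\sqrt n,\ \frac{\sqrt s}{\eps}\right\}.
\end{equation}
We have $K\leq S$ when $F=1$, and also when $S=n^2$. In both cases the spectral computations cost no more than reading the sample, and we prove matching lower bounds (Theorem~\ref{th:lower}). For row-sparse matrices with arbitrary $F$ we have $K\leq ns/\eps$. There, when $m<n/\eps$, we leave a gap of at most $1/\eps$ between upper and lower bounds.

The algorithm rests on two ideas. The first is to arrange $\tO(1/\eps)$ iterations in a binary tree and to pull each iterate slightly toward its parent. This bounds the movement of the iterates at all time scales at once. As a result, $\tO(1/\eps)$ products with matrix exponentials suffice to track all the constraints over the whole run. The second is to subsample the exponent along the same tree, so that it never has more than $\tO(K/\eps)$ coefficients off the diagonal. Coarser subsamples then serve as preconditioners, and a product with the exponential costs $\tO((K+n)/\eps)$, with no extra factor $\eps^{-1/2}$.

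Several ingredients come from earlier work. The basic iteration is an optimistic form of mirror-prox \cite{Nem04,RS13}. A single anchor point is used for variance reduction in \cite{CJST19,AM22}, and geometrically increasing regularization in \cite{All18}. Our trace estimator adapts Hutch++ \cite{MMMW21}, which was applied to differences in \cite{DM21} and along a tree in \cite{WZZ22}. The sampling estimators are those of \cite{GH16,BDGV26}. We also use elementwise sparsification \cite{AM07,AHK06}, binary merging \cite{BS80}, recursive preconditioning \cite{ST14} and the reduction of exponentials to linear systems in \cite{OSV12}.

Section~\ref{s:la} develops the linear algebra routines. Section~\ref{s:alg} describes the algorithm and proves \eqref{eq:main}. Section~\ref{s:app} gives applications and lower bounds. The appendix details the computation of exponentials.

\subsection*{Notation}
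We write $\symm_n$ for the symmetric matrices of order $n$, and $\|\cdot\|_2$, $\|\cdot\|_F$, $\|\cdot\|_{\rm tr}$ for the spectral, Frobenius and trace norms. We assume $0<\eps\le1/2$ and count operations in exact real arithmetic. The notation $\tO$ hides powers of $\log(2mn/\eps)$, and $c,C$ denote positive absolute constants.

Throughout, $N=2^L\geq1/\eps$ is an integer of order $\tO(1/\eps)$, fixed in \S\ref{ss:conv}. We set $\ell=c_0\log(2mnN)$ for a large constant $c_0$, and write $x\lesssim x'$ when $x\leq\ell^Cx'$. \emph{With high probability} means with probability at least $1-(2mnN)^{-10}$.

\section{Randomized linear algebra}\label{s:la}
\subsection{Randomized rounding}
Define a norm on $\symm_n$ by
\[
\size(M)=\max\Big\{\|M\|_2,\ \frac1{\sqrt s}\max_i\sum_l|M_{il}|,\ \frac1{F\sqrt S}\sum_{i,l}|M_{il}|\Big\}.
\]
The Cauchy--Schwarz inequality gives $\size(A_j)\leq1$. Suppose $\size(M)\leq\rho$ and $0<\delta\leq\rho$. To \emph{round $M$ at precision $\delta$}, we set
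\[
h=\ell^{-4}\max\{\delta/\sqrt n,\ \delta^2/(\rho\sqrt s)\}
\]
and replace each $M_{il}$, $i\leq l$, by one of the two nearest multiples of $h$, independently and without bias. We call the resulting symmetric matrix $\tilde M$. Zero coefficients stay zero.

\begin{lemma}\label{lem:round}
We have $\E\tilde M=M$ and $\E\|\tilde M-M\|_2^2\leq\delta^2$. With high probability, $\|\tilde M-M\|_2\leq\delta$ and $\size(\tilde M)\leq(1+1/\ell)\rho$. On this event, if $\rho/\delta=\tO(1/\eps)$, then $\tilde M$ has $\tO(K\rho/\delta)$ nonzero coefficients.
\end{lemma}
\begin{proof}
The error in coefficient $(i,l)$ is bounded by $h\leq\delta\ell^{-4}$ and has variance at most $\min\{h^2,h|M_{il}|\}$. The variances in a row therefore sum to at most $\min\{nh^2,h\rho\sqrt s\}\leq\delta^2\ell^{-4}$. The matrix Bernstein inequality \cite{Tro15} gives
\[
\mathbf P(\|\tilde M-M\|_2\geq x\delta)\leq2n\exp\big(-\ell^4x^2/(2+x)\big).
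\]
This bounds the second moment and shows that the error is at most $\delta/\ell$, except with probability $2ne^{-c\ell^2}$.

Rounding never reverses a sign, so $\E|\tilde M_{il}|=|M_{il}|$. The absolute row sums have variance at most $\rho^2\ell^{-4}$. The total absolute sum has variance at most $2h\rho F\sqrt S\leq2(\rho F\sqrt S)^2\ell^{-4}$. By the scalar Bernstein inequality, each of these $n+1$ sums, normalized as in $\size$, grows by more than $\rho/\ell$ with probability at most $e^{-c\ell^2}$. Finally, nonzero coefficients of $\tilde M$ have magnitude at least $h$, so there are at most $2\rho F\sqrt S/h$ of them.
\end{proof}

\subsection{Matrix exponentials}
Rounding also provides preconditioners. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:exp}
Let $H=M+\xi I\preceq7I$, where $\size(M)$ and $|\xi|$ are $\tO(N)$ and $M$ has $\tO(KN)$ nonzero coefficients. In time $\tO((K+n)N)$ we can construct a symmetric linear operator $R$ such that, with high probability,
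\[
\|R-e^{H/2}\|_F\leq N^{-2}
\]
and each product with $R$ costs $\tO((K+n)N)$.
\end{lemma}

\subsection{Low-rank frames}
Given $\Sigma\in\symm_n$ and $k\geq1$, draw independent standard Gaussian matrices $G\in\reals^{n\times2k}$ and $G'\in\reals^{n\times k}$. Let $Q$ be an orthonormal basis of the range of $\Sigma G$, let $\Pi=QQ^T$, and set
\[
Z=\big[\,Q,\ (I-\Pi)G'/\sqrt k\,\big].
\]
We call $Z$ a \emph{$k$-frame} for $\Sigma$. Forming it takes $2k$ products with $\Sigma$ and $O(nk^2)$ operations.

\begin{lemma}\label{lem:frame}
We have $\E ZZ^T=I$. For fixed matrices $M,M_1,\ldots,M_{2m}\in\reals^{n\times n}$, we have $\E\|MZ\|_F^4\leq3\|M\|_F^4$ and
\[
\E\max_j\big|\Tr(Z^TM_j\Sigma Z)-\Tr(M_j\Sigma)\big|^2\lesssim\frac{\|\Sigma\|_F^2\,\max_j\|M_j\|_F^2}{k^2}.
\]
\end{lemma}
\begin{proof}
Condition on $Q$. Then $\E ZZ^T=\Pi+(I-\Pi)$, and $\|MZ\|_F^2$ has mean $\|M\|_F^2$ and variance at most $2\|M\|_F^4$. The $j$-th error is a centered Gaussian quadratic form with variance at most
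\[
\frac2k\|(I-\Pi)M_j\Sigma(I-\Pi)\|_F^2\leq\frac2k\|M_j\|_F^2\|(I-\Pi)\Sigma\|_2^2.
\]
The $L^q$ norm of such a form is at most $q$ times its $L^2$ norm for $q\ge2$, so taking the maximum over $j$ costs a factor $O(\ell^2)$.

It remains to show $\E\|(I-\Pi)\Sigma\|_2^2\leq C\|\Sigma\|_F^2/k$. This is immediate if $k<4$ or $2k\geq n$. Otherwise \cite[\S10.3]{HMT11} gives
\[
\|(I-\Pi)\Sigma\|_2\leq C\big(\sigma_{k+1}(\Sigma)+\|\Sigma\|_F/\sqrt k\big)\leq2C\|\Sigma\|_F/\sqrt k
\]
except with probability $Ce^{-k}$. On the exceptional event we use the bound $\|\Sigma\|_F$.
\end{proof}

\subsection{Sampling the constraints}
\begin{lemma}\label{lem:sample}
Given $V,W\in\reals^{n\times k}$ and an integer $q\geq1$, we can compute estimates $\hat a_j$ satisfying
\[
\E\max_{j\le m}|\hat a_j-\Tr(V^TA_jW)|^2\leq C\|V\|_F^2\|W\|_F^2/q
\]
in time $\tO(nk+mrq)$, reading $\tO(mrq)$ coefficients.
\end{lemma}
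\begin{proof}
Assume $V\neq0$. Draw $(i,a)$ with probability $V_{ia}^2/\|V\|_F^2$ and, for every $j$, form $\|V\|_F^2(A_jW)_{ia}/V_{ia}$. This costs $O(s)$ per constraint, is unbiased, and has second moment at most $\|V\|_F^2\|W\|_F^2$.

If $F^2<s$, let $w$ be column $a$ of $W$, draw $l$ with probability $w_l^2/\|w\|_2^2$, and replace $(A_jW)_{ia}$ by $\|w\|_2^2(A_j)_{il}/w_l$ (by zero if $w=0$). This reads one coefficient, is still unbiased, and has second moment at most $F^2\|V\|_F^2\|W\|_F^2$. We average $\lceil F^2\rceil$ independent copies of the whole estimate.

In both cases, the mean of $q$ such samples has variance at most $\sigma^2=\|V\|_F^2\|W\|_F^2/q$. Let $\hat a_j$ be the median of an odd number $\nu$ of these means, with $\log_2m+3\le\nu=O(\ell)$. For $x\geq4$, some error exceeds $x\sigma$ with probability at most $m(2/x)^\nu\leq(2/x)^3$. Integrating gives the result.
\end{proof}

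To avoid normalizing exponentials exactly, we move the trace condition into the constraints. Let $(B_j,c_j)$, $j=1,\ldots,2m$, list the pairs $(A_i+2I,b_i+2)$ and $(A_i-2I,b_i-2)$, so that $\|B_j\|_2\leq3$. Algorithm~\ref{alg:diff} estimates the change in these constraints between two matrices.

\begin{algorithm}[ht]
\caption{Constraint differences}\label{alg:diff}
\begin{algorithmic}[1]
\REQUIRE An integer $k\leq N$, and $X,X'\succeq0$ of trace at most $8$, given through symmetric operators $R,R'$ within $N^{-2}$ of $X^{1/2},X'^{1/2}$ in Frobenius norm.
\STATE Form a $k$-frame $Z$ for $R+R'$. Set $V=(R-R')Z$ and $W=(R+R')Z$.
\STATE Estimate all $\Tr(V^TA_iW)$ by Lemma~\ref{lem:sample} with $q=kN$. Compute $\Tr(V^TW)$ exactly.
\ENSURE The resulting estimate $\hat d\in\reals^{2m}$ of $(\Tr(V^TB_jW))_j$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:diff}
Let $d_j=\Tr(B_j(X-X'))$ and $\delta^2=\|X^{1/2}-X'^{1/2}\|_F^2+1/N$. Then
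\[
\E\|\hat d-d\|_\infty^2\lesssim\frac{\delta^2}{k^2},\qquad\|\E\hat d-d\|_\infty^2\lesssim\frac{\delta^2}{kN}.
\]
\end{lemma}
\begin{proof}
We have $\|R-R'\|_F\leq3\delta$ and $\|R+R'\|_F\leq C$. Since $B_j$ is symmetric,
\[
\Tr\big((R-R')B_j(R+R')\big)=\Tr\big(B_j(R^2-R'^2)\big)=d_j+O(N^{-2}),
\]
and $N^{-4}\leq\delta^2/(kN)$. By Lemma~\ref{lem:frame}, the error made on line 1 is centered, with mean square $\lesssim\delta^2/k^2$ in the maximum norm. The same lemma gives $\E\|V\|_F^2\|W\|_F^2\leq C\delta^2$. So the error made on line 2 has mean square at most $C\delta^2/(kN)\le C\delta^2/k^2$.
\end{proof}

\section{Stochastic approximation algorithm}\label{s:alg}
For $X\succeq0$, define
\[
\phi(X)=\min_{j\leq2m}\{\Tr(B_jX)-c_j\}=g(X)-2|\Tr X-1|.
\]
This function is $3$-Lipschitz in trace norm. Because $g$ is $1$-Lipschitz,
\begin{equation}\label{eq:pen}
\phi(X)\leq g(X/\Tr X)-|\Tr X-1|\leq v^*-|\Tr X-1|,
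\end{equation}
and the outer inequality extends to $X=0$. Solving \eqref{eq:dual} thus amounts to maximizing $\phi$ over the cone.

We use the relative entropy $D(U\|X)=\Tr(U\log U-U\log X-U+X)$, treating vectors as diagonal matrices. Expanding the definition gives
\begin{equation}\label{eq:three}
\Tr\big((\log X'-\log X)(U-X')\big)=D(U\|X)-D(U\|X')-D(X'\|X).
\end{equation}
We also have
\begin{equation}\label{eq:hell}
\|U^{1/2}-X^{1/2}\|_F^2\leq D(U\|X),\qquad\|U-X\|_{\rm tr}^2\leq2\Tr(U+X)\,D(U\|X).
\end{equation}
For the first bound, sum $u\log(u/x)-u+x\geq(\sqrt u-\sqrt x)^2$ over pairs of eigenvalues, weighted by the squared inner products of the eigenvectors. The second follows because $U-X$ is the symmetric part of $(U^{1/2}-X^{1/2})(U^{1/2}+X^{1/2})$.

\subsection{A proximal step with anchors at every scale}\label{ss:stage}
Given $X_0=e^{H_0}$ and $\mu>0$, we approximately solve the game
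\[
\max_{X\succeq0}\min_{y\in\Delta_{2m}}\ \Phi(X,y)\equiv\sum_jy_j\big(\Tr(B_jX)-c_j\big)-\mu D(X\|X_0).
\]

\paragraph{The tree.} For $1\leq t<N$, let $k_t$ be the largest power of two dividing $t$, and call $p(t)=t-k_t$ the parent of $t$. Set $k_0=N$. The \emph{ancestors} of $t$ are $t,p(t),p(p(t)),\ldots,0$. Equivalently, $\tau$ is an ancestor of $t$ when $t$ belongs to $I_\tau=\{\tau,\ldots,\tau+k_\tau-1\}$. Each index has at most $L+1$ ancestors and $L$ children, and
\begin{equation}\label{eq:tree}
k_{p(t)}\geq2k_t,\qquad\sum_{t=0}^{N-1}k_t\leq(L+1)N.
\end{equation}

Let $a=1/(2L)$. Consider the walk started at $N-1$ which moves from $t$ to $p(t)$ with probability $a$, and to $t-1$ otherwise, until it reaches $0$. Write $\pi_{t\tau}$ for its transition probabilities and $w_t$ for the probability that it visits $t$. The $w_t$ are computed by a backward recursion. The walk misses $t$ only by jumping from some $t'$ with $p(t')<t<t'$, and there is at most one such $t'$ for each value of $k_{t'}$. Hence $1/2\leq w_t\leq1$. Summing increments along the walk shows that every nonnegative sequence $\psi$ satisfies
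\begin{equation}\label{eq:tel}
\sum_{t\geq1}w_t\Big(\sum_\tau\pi_{t\tau}\psi_\tau-\psi_t\Big)=\psi_0-\psi_{N-1}\leq\psi_0.
\end{equation}

\begin{algorithm}[ht]
\caption{Proximal step}\label{alg:stage}
\begin{algorithmic}[1]
\REQUIRE $H_0$ with $\Tr e^{H_0}\leq8$, step sizes $\alpha\leq\eta\leq1$, and $\mu\leq1/\alpha$.
\STATE Let $y_0=z_0\in\Delta_{2m}$ be uniform. Get $\hat d_0$ from Algorithm~\ref{alg:diff} on $(N,X_0,0)$ and set $\hat u_0=\hat d_0-(c_j)_j$.
\FOR{$t=1$ to $N-1$}
\STATE Define $y_t\in\Delta_{2m}$ by $y_t\propto\exp(\sum_\tau\pi_{t\tau}\log z_\tau-\eta\hat u_{t-1})$.
\STATE Let $\hat B_t$ be the mean of $N$ matrices $B_j$ drawn independently from $y_t$, and set
\[
H_t^+=\Big(\sum_\tau\pi_{t\tau}H_\tau+\alpha\mu H_0+\alpha\hat B_t\Big)\Big/(1+\alpha\mu).
\]
\STATE Round the recent part of $H_t^+$, as described below, to get $H_t'$.
\STATE Set $H_t=H_t'-\gamma_tI$, with $\gamma_t$ described below. Write $X_t=e^{H_t}$.
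\STATE Get $\hat d_t$ from Algorithm~\ref{alg:diff} on $(k_t,X_t,X_{p(t)})$ and set $\hat u_t=\hat u_{p(t)}+\hat d_t$.
\STATE Define $z_t\in\Delta_{2m}$ by $z_t\propto\exp(\sum_\tau\pi_{t\tau}\log z_\tau-\eta\hat u_t)$.
\ENDFOR
\ENSURE $\bar y=\sum_{t\geq1}w_ty_t/\sum_{t\geq1}w_t$, and $H_t$ for an index $t\geq1$ drawn with probability proportional to $w_t$.
\end{algorithmic}
\end{algorithm}

The matrices $X_t$ in Algorithm~\ref{alg:stage} are never formed. They are accessed only through Lemma~\ref{lem:exp}.

\paragraph{Line 5.} We store $H_t-H_0$ as a multiple of $I$ plus a combination, with coefficients in $[0,1]$, of sparse blocks $G_\tau$ indexed by the nonzero ancestors of $t$. The ancestors of $t-1$ are those of $p(t)$ together with the indices $t-2^i$ for $2^i<k_t$. So $H_t^+-H_0$ consists of a multiple of $I$, the blocks of $p(t)$, and a remainder $G_t^+$. This remainder is a combination, with coefficients in $[0,1]$, of the blocks $G_{t-2^i}$ and of $\alpha$ times an average of input matrices.

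We replace $G_t^+$ by its rounding $G_t$ at precision $\alpha\sqrt{k_t/N}$, using the size bound $\rho_t=\alpha k_t(1+1/\ell)^{\log_2k_t}$. This bound holds by induction as long as the high probability event of Lemma~\ref{lem:round} occurs, since
\[
\size(G_t^+)\leq\alpha+\sum_{2^i<k_t}\alpha2^i(1+1/\ell)^{i+1}\leq\rho_t.
\]
The ratio of size to precision is at most $3N$. Hence
\begin{equation}\label{eq:block}
\size(G_t)\leq3\alpha k_t,\qquad G_t\text{ has }\tO(KN)\text{ nonzero coefficients.}
\end{equation}

\paragraph{Line 6.} The matrix $H_t'$ is within $4\alpha$ in spectral norm of a convex combination of earlier iterates. By convexity of $\Tr\exp$ and induction, $\Tr e^{H_t'}\leq8e^4$, so $H_t'\preceq7I$. Let $R$ be the operator of Lemma~\ref{lem:exp} for $H'_t$. The mean $\chi$ of $\|Rx\|_2^2$ over $O(\ell)$ standard Gaussian vectors $x$ is within a factor $3/2$ of $\|R\|_F^2$ with high probability. Taking $\gamma_t=\max\{0,\log(\chi/4)\}$ then ensures
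\begin{equation}\label{eq:cap}
\Tr X_t\leq8,\qquad\text{and}\qquad\Tr X_t\geq2\ \text{ whenever }\gamma_t>0.
\end{equation}

\paragraph{Failures.} The complete method relies on $O(N^2)$ high probability events, which all occur with probability at least $0.99$. For the analysis, we modify the process at the first failure. A failed exponential or trace estimate is replaced by its exact value, while a failed rounding on line 5 is kept. From then on, line 5 is skipped, and exponentials and the trace $\chi$ are exact. In this process \eqref{eq:cap} and the hypotheses of Lemma~\ref{lem:diff} always hold, and the rounding errors are conditionally centered with the second moment given by Lemma~\ref{lem:round}. Expectations below refer to this process.

\begin{lemma}\label{lem:stage}
Let $\kappa$ be a large enough fixed power of $\ell$ and let $\eta=1/\kappa$. For every fixed $y\in\Delta_{2m}$,
\[
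\E\sup_{U\succeq0,\ \Tr U\leq2}\Big\{\sum_{t\geq1}w_t\big[\Phi(U,y_t)-\Phi(X_t,y)+\mu D(U\|X_t)\big]-\frac{D(U\|X_0)}\alpha\Big\}\leq\kappa^2.
\]
\end{lemma}
\begin{proof}
\emph{The matrix player.} Write $B(y)=\sum_jy_jB_j$ and
\[
\Xi_t=\hat B_t-B(y_t)+(1+\alpha\mu)(H_t'-H_t^+)/\alpha.
\]
Conditionally on everything preceding line 4, $\Xi_t$ is centered. Martingale differences $Y_i\in\symm_n$ satisfy
\begin{equation}\label{eq:type}
\E\Big\|\sum_iY_i\Big\|_2^2\leq C\log(2n)\sum_i\E\|Y_i\|_2^2
\end{equation}
(see \cite{JN08}). Together with Lemma~\ref{lem:round}, this gives $\E\|\Xi_t\|_2^2\lesssim k_t/N$, hence $\sum_t\E\|\Xi_t\|_2^2\lesssim1$ by \eqref{eq:tree}. Lines 4--6 can be written
\[
\alpha(B(y_t)+\Xi_t)=\sum_\tau\pi_{t\tau}(H_t-H_\tau)+\alpha\mu(H_t-H_0)+(1+\alpha\mu)\gamma_tI.
\]
Take the inner product with $U-X_t$. By \eqref{eq:cap} we have $\gamma_t\Tr(U-X_t)\leq0$, so \eqref{eq:three} yields
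\begin{multline}\label{eq:X}
\Phi(U,y_t)-\Phi(X_t,y_t)+\mu D(U\|X_t)\leq\Tr(\Xi_t(X_t-U))\\
+\frac1\alpha\Big(\sum_\tau\pi_{t\tau}\big[D(U\|X_\tau)-D(X_t\|X_\tau)\big]-D(U\|X_t)\Big).
\end{multline}

\emph{The vector player.} Let $u_t=(\Tr(B_jX_t)-c_j)_j$, so that $\Phi(X_t,y_t)-\Phi(X_t,y)=u_t^T(y_t-y)$. Apply \eqref{eq:three} to line 8 with comparison point $y$, and to line 3 with comparison point $z_t$. Adding the two identities gives
\begin{multline}\label{eq:y}
\hat u_t^T(y_t-y)=(\hat u_t-\hat u_{t-1})^T(y_t-z_t)\\
+\frac1\eta\Big(\sum_\tau\pi_{t\tau}\big[D(y\|z_\tau)-D(y_t\|z_\tau)\big]-D(y\|z_t)-D(z_t\|y_t)\Big).
\end{multline}

\emph{Summation.} Define the expected movement
\[
\mathcal M=\E\sum_{t\geq1}\big[D(X_t\|X_{t-1})+D(X_t\|X_{p(t)})+D(y_t\|z_{p(t)})+D(z_t\|y_t)\big].
\]
It is finite, since the $H_t$ are bounded and the $\hat u_t$ are integrable. Sum \eqref{eq:X} and \eqref{eq:y} with weights $w_t$, and use \eqref{eq:tel}, $w_t\geq1/2$ and $\alpha\leq\eta$. The expectation in the lemma is at most
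\begin{equation}\label{eq:sum}
\frac{\log(2m)}\eta-\frac a{2\eta}\mathcal M+\E(T_1+T_2+T_3),
\end{equation}
where, with sums over $t\geq1$,
\begin{align*}
T_1&=\sum w_t\Tr(\Xi_tX_t)+2\Big\|\sum w_t\Xi_t\Big\|_2,\\
T_2&=\sum w_t(\hat u_t-\hat u_{t-1})^T(y_t-z_t),\qquad T_3=\sum w_t(u_t-\hat u_t)^T(y_t-y).
\end{align*}
We now show that $\E T_i\lesssim1+\mathcal M$ for $i=1,2,3$, with factors independent of $\alpha,\eta,\mu$.

Since $\E\Tr(\Xi_tX_{t-1})=0$, we may replace $X_t$ by $X_t-X_{t-1}$ in $\E T_1$. The bound then follows from Cauchy--Schwarz, \eqref{eq:hell} and \eqref{eq:type}.

Let $e_\tau$ be the error in $\hat d_\tau$, and $\bar e_\tau$ its conditional mean given everything preceding that call to Algorithm~\ref{alg:diff}. Then $\hat u_t-u_t$ is the sum of the $e_\tau$ over the ancestors of $t$. Lemma~\ref{lem:diff} and \eqref{eq:hell} give
\begin{equation}\label{eq:err}
\E\sum_{\tau\geq0}k_\tau^2\|e_\tau\|_\infty^2\lesssim1+\mathcal M,\qquad\E\sum_{\tau\geq0}k_\tau N\|\bar e_\tau\|_\infty^2\lesssim1+\mathcal M.
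\end{equation}
We have $\sum_t\|\hat u_t-u_t\|_\infty^2\leq(L+1)\sum_\tau k_\tau\|e_\tau\|_\infty^2$ and $\|u_t-u_{t-1}\|_\infty\leq3\|X_t-X_{t-1}\|_{\rm tr}$. Therefore $\E\sum_t\|\hat u_t-\hat u_{t-1}\|_\infty^2\lesssim1+\mathcal M$, and Cauchy--Schwarz with \eqref{eq:hell} bounds $\E T_2$.

For the last term, write
\[
T_3=\sum_{\tau\geq0}\ \sum_{t\in I_\tau,\,t\geq1}w_t\,e_\tau^T\big[(y-y_\tau)+(y_\tau-y_t)\big].
\]
The vector $y_\tau$ is fixed before $e_\tau$ is drawn. So the terms in $y-y_\tau$ have expectation at most
\[
2\E\sum_\tau k_\tau\|\bar e_\tau\|_\infty\leq2\Big(\E\sum_\tau k_\tau N\|\bar e_\tau\|_\infty^2\Big)^{1/2}\Big(\sum_\tau\frac{k_\tau}N\Big)^{1/2}\lesssim1+\mathcal M.
\]
The remaining terms sum to at most
\begin{equation}\label{eq:cs}
\Big(\sum_\tau k_\tau^2\|e_\tau\|_\infty^2\Big)^{1/2}\Big(\sum_\tau\frac1{k_\tau}\sum_{t\in I_\tau}\|y_t-y_\tau\|_1^2\Big)^{1/2}.
\end{equation}
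Expand $y_t-y_\tau$ along the path from $t$ to $\tau$, which has at most $L$ edges. For each strict ancestor $\tau$ of an index $\sigma$, the edge $(\sigma,p(\sigma))$ is used by $k_\sigma$ indices $t$. By \eqref{eq:tree}, the ratios $k_\sigma/k_\tau$ sum to at most one over these ancestors. Hence
\begin{align*}
\sum_\tau\frac1{k_\tau}\sum_{t\in I_\tau}\|y_t-y_\tau\|_1^2&\leq L\sum_{\sigma\geq1}\|y_\sigma-y_{p(\sigma)}\|_1^2\\
&\leq2L\sum_{\sigma\geq1}\big(\|y_\sigma-z_{p(\sigma)}\|_1^2+L\|z_\sigma-y_\sigma\|_1^2\big).
\end{align*}
This has expectation $\lesssim\mathcal M$ by \eqref{eq:hell}. With \eqref{eq:err} and \eqref{eq:cs}, it bounds $\E T_3$.

Thus $\E(T_1+T_2+T_3)\leq\kappa_0(1+\mathcal M)$ for a fixed power $\kappa_0$ of $\ell$. If $\kappa\geq\max\{4L\kappa_0,2\log(2m)\}$, then \eqref{eq:sum} is at most $\kappa\log(2m)+\kappa_0\leq\kappa^2$.
\end{proof}

\subsection{Convergence}\label{ss:conv}
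An average of the $X_t$ would be expensive to factor. We instead repeat Algorithm~\ref{alg:stage} with increasing regularization, until a single exponential is nearly optimal. Let $\eps_0=\eps/6$, let $J\geq100$ be the least integer with $2^J\geq20(2J+1)\log(2n)/\eps_0^2$, and set
\[
\theta=\frac{\eps_0}{2J+1},\qquad\mu_i=\frac{2^i\theta}{\log(2n)},\qquad\alpha_i=\frac{2^{-i}}\kappa.
\]
Let $N$ be the least power of two with $N\geq\ell^{c_1}/\eps$, for a large enough constant $c_1$.

Start from $Y_0=I/n$. For $i=0,\ldots,J-1$, run Algorithm~\ref{alg:stage} from $\log Y_i$ with parameters $\mu_i$, $\alpha_i$ and $\eta=1/\kappa$, and call its matrix output $\log Y_{i+1}$. Then take the operator $R$ of Lemma~\ref{lem:exp} for $\log Y_J$, an $N$-frame $Z$ for $R$, and $V=RZ$. We return $X=VV^T/\|V\|_F^2$. We also return the vector $y\in\Delta_m$ obtained from the output $\bar y$ of the first run by adding the two weights attached to each $A_j$.

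\begin{theorem}\label{th:main}
With probability at least $9/10$, the pair $(X,y)$ is an $\eps$-solution. The matrix $X$ is given by a factor with $\tO(1/\eps)$ columns. The algorithm reads $\tO((mr+S)/\eps^2)$ coefficients and runs in time
\[
\tO\left(\frac{mr+S+F\sqrt S\min\{\sqrt n,\sqrt s/\eps\}}{\eps^2}\right).
\]
\end{theorem}
\begin{proof}
We prove correctness here and bound the cost in \S\ref{ss:cost}. Let
\[
v_i=\max_{U\succeq0}\ \phi(U)-\mu_iD(U\|Y_i),
\]
and let $U_i$ be a maximizer, which exists by \eqref{eq:pen}. We claim that, with probability at least $0.99$,
\begin{equation}\label{eq:inv}
v_i\geq v^*-(2i+1)\theta,\qquad i=0,\ldots,J.
\end{equation}
This holds for $i=0$ because $D(U\|I/n)\leq\log n$ when $\Tr U=1$. Whenever it holds for $i$, \eqref{eq:pen} gives
\begin{equation}\label{eq:near}
\phi(U_i)\geq v^*-\eps_0,\qquad|\Tr U_i-1|+\mu_iD(U_i\|Y_i)\leq\eps_0.
\end{equation}

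Condition on such a $Y_i$, with $i<J$. By the minimax theorem there is $y^+\in\Delta_{2m}$ with $\Phi(\cdot,y^+)\leq v_i$ on the cone, while $\Phi(U_i,\cdot)\geq v_i$ on the simplex. Apply Lemma~\ref{lem:stage} with $U=U_i$ and $y=y^+$. Since $\sum_{t\ge1}w_t\geq N/4$,
\[
\mu_i\E D(U_i\|Y_{i+1})\leq\frac4N\Big(\frac{\eps_0}{\alpha_i\mu_i}+\kappa^2\Big)=\frac4N\big(\kappa(2J+1)\log(2n)+\kappa^2\big)\leq\frac\theta{100J}.
\]
So $\mu_iD(U_i\|Y_{i+1})\leq\theta$, except with probability $1/(100J)$. In that case
\[
v_{i+1}\geq\phi(U_i)-2\mu_iD(U_i\|Y_{i+1})\geq v_i-2\theta,
\]
which proves \eqref{eq:inv}.

By \eqref{eq:near}, \eqref{eq:hell} and the choice of $J$, we have $\|U_J-Y_J\|_{\rm tr}^2\leq20\eps_0/\mu_J\leq\eps_0^2$. Hence $\phi(Y_J)\geq v^*-4\eps_0$. Lemma~\ref{lem:frame}, with $\Sigma=R$ and $M_j=RB_j$, shows that $\E|\phi(VV^T)-\phi(Y_J)|\lesssim1/N$. This difference is therefore at most $\eps_0$ with probability $0.99$. Then \eqref{eq:pen} gives $V\neq0$ and $g(X)\geq v^*-5\eps_0$.

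Finally, apply Lemma~\ref{lem:stage} to the first run, with the corresponding $y^+$, and restrict the supremum to $\Tr U=1$. Since $\Phi(X_t,y^+)\leq v_0\leq v^*$, we get
\[
\E f(y)-v^*\leq\mu_0\log n+\frac4N(\kappa\log n+\kappa^2)\leq2\theta.
\]
As $f(y)\geq v^*$, Markov's inequality gives $f(y)\leq v^*+200\theta\leq v^*+\eps_0$ with probability $0.99$. Including the failures of \S\ref{ss:stage}, we obtain $f(y)-g(X)\leq6\eps_0=\eps$ with probability at least $0.96$.
\end{proof}

\subsection{Complexity}\label{ss:cost}
Assume that no failure occurs; the algorithm is stopped if it exceeds the bounds below. Every exponent is a combination of at most $JL$ blocks and of $I$. By \eqref{eq:block}, its sparse part has size $\tO(N)$ and $\tO(KN)$ nonzero coefficients. The coefficient of $I$ starts at $-\log n$, and its largest magnitude so far grows by $O(1)$ per iteration. So Lemma~\ref{lem:exp} applies throughout. Iteration $t$ of Algorithm~\ref{alg:stage} has the following costs.
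\begin{itemize}
\item Lines 3 and 8 take $O(m)$ operations.
\item Lines 4 and 5 read $N$ input matrices and take $\tO(m+(S+K)N)$ operations.
\item Line 6 builds one operator and applies it $O(\ell)$ times, in time $\tO((K+n)N)$.
\item Line 7 makes $O(k_t)$ products with exponentials, orthogonalizes $2k_t$ vectors and reads $\tO(mrk_tN)$ coefficients. Its total cost is $\tO((K+n+mr)k_tN)$.
\end{itemize}
Line 1 and the final frame cost no more than line 7 with $k_t=N$. Summing with \eqref{eq:tree} over the $J=\tO(1)$ runs gives $\tO((mr+S)N^2)$ reads and $\tO((mr+S+K)N^2)$ operations. This completes the proof of Theorem~\ref{th:main}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c}
Class&Previous \cite{GH16,BDGV26}&Theorem~\ref{th:main}&Lower bound\\\hline
$\|A_j\|_F\leq1$&$m/\eps^2+\min\{S/\eps^{4.5},n^2/\eps^{2.5}\}$&$(m+S)/\eps^2$&$(m+S)/\eps^2$\\
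Dense&$mn/\eps^2+n^2/\eps^{2.5}$&$(m+n)n/\eps^2$&$(m+n)n/\eps^2$\\
$s$ per row&$ms/\eps^2+ns/\eps^{4.5}$&$ms/\eps^2+ns/\eps^3$&$(m+n)s/\eps^2$
\end{tabular}
\caption{Main terms in the running time, up to logarithmic factors. The lower bounds hold in the range of Theorem~\ref{th:lower}. The first is in terms of $m,S,\eps$ and uses instances with $S=2n$.}\label{tab}
\end{table}

Table~\ref{tab} compares these bounds with earlier ones. Note also that rounding creates no new nonzero positions, and that Chebyshev iterations without preconditioning solve the linear systems of the appendix with $\tO(\sqrt N)$ products. So $K$ can be replaced by $\sqrt\eps\min\{n^2,mS\}$ when this is smaller. Our bound is then never worse than that of \cite{BDGV26}, even for small $m$.

\subsection{Estimating the duality gap}\label{ss:gap}
Both objective values can be estimated to precision $\eps$ within the time \eqref{eq:main}. For $g(X)$, apply Lemma~\ref{lem:sample} to the factor of $X$. For $f(y)$, average $\tO(\eps^{-2})$ matrices drawn from $y$, round the result at precision $\eps/3$, and run $\tO(\eps^{-1/2})$ randomized Lanczos iterations \cite{KW92}. Repeating the algorithm and keeping the pair with the best estimated gap then raises the success probability to $1-\beta$, at the price of a factor polylogarithmic in $1/\beta$.

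\section{Applications \& lower bounds}\label{s:app}
\subsection{Spectral norm minimization}
Consider the problem of \cite{dA11} over an $\ell_1$ ball,
\[
\min_{\|y\|_1\leq\rho}\ \Big\|\sum_{j=1}^py_jA_j+A_0\Big\|_2-b^Ty.
\]
Let $M$ range over the $2p$ matrices $A_0\pm\rho A_j$, and let $\omega$ bound their spectral norms. After division by $\omega$, this is problem \eqref{eq:prob} for the block diagonal matrices $\mathop{\bf diag}(M,-M)/\omega$ with offsets $\pm\rho b_j/\omega$. Suppose each $M$ has at most $S\geq n$ coefficients and numerical rank $\|M\|_F^2/\|M\|_2^2\leq r_0$. Theorem~\ref{th:main} then reaches precision $\eps\omega$ in time $\tO((pr_0+S\sqrt{r_0})/\eps^2)$, without any assumption on the solution.

\subsection{Semidefinite programs in standard form}
Consider maximizing $\Tr(A_0X)$ subject to $\Tr(A_jX)\leq b_j$, $X\succeq0$ and $\Tr X\leq\rho$, where all $\|A_j\|_2\le1$. Add a slack coordinate to fix the trace, divide by $\rho$, and turn the objective into a constraint with a guessed threshold. If the program is feasible, bisection on the threshold using \S\ref{ss:gap} finds a matrix whose suboptimality and constraint violations are $O(\eps\rho)$, in time \eqref{eq:main}.

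\subsection{Lower bounds}
Lower bounds of this kind appear in \cite{CHW12,GH16}. We give a direct proof covering the classes of Table~\ref{tab}. The algorithm knows $b$ and the positions of the stored coefficients, and pays only for reading their values.

\begin{theorem}\label{th:lower}
Suppose $\eps\leq c/\log(mn)$ and $\min\{m,n\}\geq C/\eps^2$. Consider an algorithm which, on every instance in a class, returns an explicit feasible $X$ with $g(X)\geq v^*-\eps$ with probability at least $9/10$. In the worst case it must read
\begin{enumerate}
\item[(a)] $\Omega\big((m+n)s/(\eps^2\log(mn))\big)$ coefficients, for the class with $\|A_j\|_2\leq1$ and at most $s$ coefficients per row, where $C\leq s\leq n$;
\item[(b)] $\Omega\big((m+S)/(\eps^2\log(mn))\big)$ coefficients, for the class with $\|A_j\|_F\leq1$ and $S=2n$.
\end{enumerate}
\end{theorem}
\begin{proof}
In this proof $\ell=c_0\log(mn)$. We use two groups of coordinates, of sizes $p$ and $q$ with $p+q<n$, and write $X_{11},X_{12}$ for the corresponding blocks of $X$. A linear form $\langle G,X_{12}\rangle$ is represented by the symmetric matrix with off-diagonal blocks $G/2$ and $G^T/2$. Let $u\in\reals^p$ and $u'\in\reals^q$ be the unit vectors with equal positive coordinates. We choose a pattern $P\in\{0,1\}^{p\times q}$ and a matrix $E$ as follows.
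\begin{itemize}
\item In case (a), $p=q=\Theta(n)$ and $P$ is block diagonal, with equal all-ones blocks of order $\Theta(s)$. The matrix $E$ is the normalized adjacency matrix of a bipartite expander of constant degree.
\item In case (b), $p=1$, $q=n-2$, $P$ is all ones and $E=u'^T$.
\end{itemize}
In both cases $q\geq\eps^{-2}$, $Eu'=u$, $\|E\|_2=1$, and the other singular values of $E$ are at most $1-c$. If $M$ is the number of ones in $P$, then $\|P\|_2=u^TPu'=M/\sqrt{pq}$.

Let $G_1,\ldots,G_k$ be supported on $P$, with independent $\mathcal N(0,\sigma^2)$ coefficients, where $\sigma^2=p/(\ell M)$. By Gaussian norm bounds, with probability $0.99$ they all have spectral norm at most $1/2$ in case (a), and Frobenius norm at most $1/2$ in case (b). The instances below then belong to the class. We describe each instance by the affine functions whose minimum is $g$, and repeat the deterministic one to reach $m$ constraints. Suppose the algorithm reads at most $Q$ values. It suffices to prove
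\[
Q\geq\frac{cM}{\ell\eps^2}\qquad\text{and}\qquad Q\geq\frac{c\,mM}{q\ell\eps^2}.
\]

\emph{First bound.} Let $k=\lfloor1/(64\ell\eps^2)\rfloor$ and $\gamma=1/(4\sqrt{\ell k})\geq2\eps$. Use the functions
\[
\langle G_j,X_{12}\rangle\quad(j\leq k),\qquad\gamma-\Tr\big((I-EE^T)X_{11}\big).
\]
The vectors $G_j^Tu$ are independent $\mathcal N(0,I/(\ell q))$, and $k\leq q/16$. With probability $0.99$, the matrix they form has smallest singular value at least $1/(2\sqrt\ell)$. There is then a unit vector $x$ with $u^TG_jx\geq2\gamma$ for all $j$. The projector on $(u,x,0)/\sqrt2$ shows that $v^*\geq\gamma$.

Let $\bar G$ be the mean of the $G_j$. A successful output satisfies $\langle\bar G,X_{12}\rangle\geq\gamma/2$ and $\Tr((I-uu^T)X_{11})\leq C\eps$. As $X\succeq0$, the latter gives $\|(I-uu^T)X_{12}\|_{\rm tr}\leq C\sqrt\eps$. Also $\|\bar G\|_2\leq1/\sqrt k=4\gamma\sqrt\ell$ with probability $0.99$. Since $\eps\ell$ is small, the vector $w=X_{12}^Tu$, of norm at most one, must satisfy $u^T\bar Gw\geq\gamma/4$ with probability at least $0.8$.

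Split $\bar G^Tu$ into the contributions of read and unread coefficients. The first is a martingale, with mean square norm at most $Q\sigma^2/(pk^2)=16\gamma^2Q/(Mk)$. Given the transcript of the algorithm, the inner product of the second with $w$ is a centered Gaussian of variance at most $16\gamma^2/q$. Therefore
\[
\E(u^T\bar Gw)^2\leq32\gamma^2\big(Q/(Mk)+1/q\big),
\]
which forces $Q\geq cMk$.

\emph{Second bound.} Let $k=\lfloor(m-1)/2\rfloor$ and use the functions
\[
X_{nn}/2\pm\langle G_j,X_{12}\rangle\quad(j\leq k),\qquad g_0(X)=\big(\langle E,X_{12}\rangle-1/2\big)/10.
\]
Call this distribution $\mathbf P_0$. Under $\mathbf P_j$, we add $\delta P/\|P\|_2$ to $G_j$, where $\delta=440\eps$. Let $v=(u,u',0)/\sqrt2$. The variables $u^TG_iu'$ have variance $1/(\ell q)$, so with probability $0.99$ they are all within $\eps$ of their means. On this event, the matrix $vv^T$ shows that $v^*\geq-\eps$ under $\mathbf P_0$. The matrix $(1-\delta)vv^T+\delta e_ne_n^T$ shows that $v^*\geq-\delta/20$ under $\mathbf P_j$.

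Call an output \emph{regular} if it is feasible and $g_0(X)\geq-2\eps$. It then satisfies $X_{nn}\leq40\eps$ and, by the spectral gap of $E$, $\|X-vv^T\|_{\rm tr}\leq C\sqrt\eps$. On the events above, a successful output is regular under $\mathbf P_0$. Under either $\mathbf P_0$ or $\mathbf P_j$, a successful regular output satisfies
\begin{equation}\label{eq:int}
|\langle G_j,X_{12}\rangle|\leq\delta/10.
\end{equation}
So under each law, the output is regular and violates \eqref{eq:int} with probability at most $0.12$.

Suppose $Q\leq ckM/(q\ell\eps^2)$. Let $Q_j$ count the coefficients of $G_j$ that are read, and choose $j$ with $\E_0Q_j\leq Q/k$. The relative entropy between the laws of the transcript under $\mathbf P_0$ and $\mathbf P_j$ is
\[
\frac{\delta^2\E_0Q_j}{2\sigma^2\|P\|_2^2}=\frac{\delta^2\ell q\,\E_0Q_j}{2M}.
\]
For small $c$, their total variation distance is thus at most $0.01$, and $\mathbf P_0(Q_j>M/2)\leq0.01$. The transcripts with a regular output and $Q_j\leq M/2$ then have $\mathbf P_0$-probability at least $0.87$.

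Fix such a transcript, and let $P'$ be the part of $P$ left unread in $G_j$, so that $\|P'\|_2\leq\|P\|_2$. The two conditional laws of $\langle G_j,X_{12}\rangle$ are Gaussian, with means differing by
\[
\delta\langle P',X_{12}\rangle/\|P\|_2\geq\delta(1/4-C\sqrt\eps)>\delta/5.
\]
One of these means lies outside $[-\delta/10,\delta/10]$, so that law violates \eqref{eq:int} with probability at least $1/2$. The two probabilities of a regular output violating \eqref{eq:int} therefore sum to at least $0.87/2-0.01>0.24$, a contradiction.
\end{proof}

\section{Appendix}
We prove Lemma~\ref{lem:exp} by reducing the exponential to a linear system, which we solve with a chain of increasingly sparse preconditioners.

\paragraph{Rational approximation.} For every large enough $d$, there is a polynomial $\varphi_d$ of degree $d$ with
\[
\sup_{x\geq0}\big|e^{-x}-\varphi_d\big((1+x/d)^{-1}\big)\big|\leq2^{-cd}
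\]
(see \cite{SSV75,OSV12}). After decreasing $c$, we can take the Chebyshev interpolant of $z\mapsto e^{d-d/z}$ on $[0,1]$. Since $\varphi_d$ is bounded by $2$ on this interval, its coefficients are at most $2^{O(d)}$ in magnitude.

Take $d=O(\ell)$ large enough and let $W=(2d+7)I-H\succeq2dI$. Then $e^{7/2}\varphi_d(2dW^{-1})$ is within $N^{-2}/2$ of $e^{H/2}$ in Frobenius norm. It is therefore enough to construct a symmetric linear operator within $2^{-Cd}$ of $W^{-1}$ in spectral norm.

\paragraph{Chebyshev iterations.} We use the following standard fact. Suppose $A,Z\succ0$ and the eigenvalues of $ZA$ lie in a known interval whose endpoints have ratio $\chi$. Then $O(\sqrt\chi\log(2/\zeta))$ products with $A$ and $Z$ apply a fixed symmetric linear operator lying between $(1-\zeta)A^{-1}$ and $(1+\zeta)A^{-1}$.

\paragraph{Recursive preconditioning.} Let $\rho=\tO(N)$ bound $\size(M)$ and $\|W\|_2$. Let $\Gamma$ be a large constant, and let $i_*$ be the least integer with $\Gamma^{i_*}\geq\rho$. We construct symmetric operators $Z_i$, for $0\leq i\leq i_*$, such that
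\begin{equation}\label{eq:chain}
\tfrac12(W+\Gamma^iI)^{-1}\preceq Z_i\preceq2(W+\Gamma^iI)^{-1}.
\end{equation}
Take $Z_{i_*}=\Gamma^{-i_*}I$. For $i<i_*$, obtain $W_i$ from $W+\Gamma^iI$ by rounding $M$ at precision $\Gamma^i/4$. The failure probability in the proof of Lemma~\ref{lem:round} is $O(ne^{-c\ell^2})$, so all these roundings succeed with high probability. Then
\[
\tfrac34(W+\Gamma^iI)\preceq W_i\preceq\tfrac54(W+\Gamma^iI),
\]
and $W_i$ has $n+\tO(K\rho/\Gamma^i)$ nonzero coefficients. Forming all the $W_i$ costs $\tO(KN+n)$.

By \eqref{eq:chain} at level $i+1$, the eigenvalues of $Z_{i+1}W_i$ lie in $[3/(8\Gamma),5/2]$. So $C\sqrt\Gamma$ Chebyshev iterations define an operator $Z_i$ between $\frac34W_i^{-1}$ and $\frac54W_i^{-1}$, and this operator satisfies \eqref{eq:chain}. Choose $\Gamma$ so that $C\sqrt\Gamma\leq\Gamma$. One product with $Z_0$ then uses at most $\Gamma^{i+1}$ iterations at level $i$, and costs
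\[
\sum_{i\leq i_*}\Gamma^{i+1}\,\tO\big(n+K\rho/\Gamma^i\big)=\tO((K+n)N).
\]
Finally $W\preceq W+I\preceq2W$, so $O(d)$ Chebyshev iterations with $W$, preconditioned by $Z_0$, approximate $W^{-1}$ to precision $2^{-Cd}$. Each costs $\tO((K+n)N)$, which proves Lemma~\ref{lem:exp}.\qed

\small
\begin{thebibliography}{MMMW21}
\bibitem[AM07]{AM07} D. Achlioptas and F. McSherry. Fast computation of low-rank matrix approximations. \emph{J. ACM}, 2007.
\bibitem[AM22]{AM22} A. Alacaoglu and Y. Malitsky. Stochastic variance reduction for variational inequality methods. \emph{COLT}, 2022.
\bibitem[All18]{All18} Z. Allen-Zhu. How to make the gradients small stochastically. \emph{NeurIPS}, 2018.
\bibitem[AHK06]{AHK06} S. Arora, E. Hazan and S. Kale. A fast random sampling algorithm for sparsifying matrices. \emph{RANDOM}, 2006.
\bibitem[BBN13]{BBN13} M. Baes, M. B\"urgisser and A. Nemirovski. A randomized mirror-prox method for solving structured large-scale matrix saddle-point problems. \emph{SIAM J. Optim.}, 2013.
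\bibitem[BS80]{BS80} J. Bentley and J. Saxe. Decomposable searching problems I. \emph{J. Algorithms}, 1980.
\bibitem[BDGV26]{BDGV26} F. Brand\~ao, A. Dalzell, A. Gily\'en and F. Vasconcelos. Solving sparse SDPs in sublinear time: a classical algorithm inspired by the quantum OR lemma. arXiv:2609.40302, 2026.
\bibitem[CDST19]{CDST19} Y. Carmon, J. Duchi, A. Sidford and K. Tian. A rank-1 sketch for matrix multiplicative weights. \emph{COLT}, 2019.
\bibitem[CJST19]{CJST19} Y. Carmon, Y. Jin, A. Sidford and K. Tian. Variance reduction for matrix games. \emph{NeurIPS}, 2019.
\bibitem[CHW12]{CHW12} K. Clarkson, E. Hazan and D. Woodruff. Sublinear optimization for machine learning. \emph{J. ACM}, 2012.
\bibitem[d'A11]{dA11} A. d'Aspremont. Subsampling algorithms for semidefinite programming. \emph{Stochastic Systems}, 2011. arXiv:0803.1990.
\bibitem[DM21]{DM21} P. Dharangutte and C. Musco. Dynamic trace estimation. \emph{NeurIPS}, 2021.
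\bibitem[GH16]{GH16} D. Garber and E. Hazan. Sublinear time algorithms for approximate semidefinite programming. \emph{Math. Program.}, 2016.
\bibitem[GK95]{GK95} M. Grigoriadis and L. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. \emph{Oper. Res. Lett.}, 1995.
\bibitem[HMT11]{HMT11} N. Halko, P.-G. Martinsson and J. Tropp. Finding structure with randomness. \emph{SIAM Review}, 2011.
\bibitem[JN08]{JN08} A. Juditsky and A. Nemirovski. Large deviations of vector-valued martingales in 2-smooth normed spaces. arXiv:0809.0813, 2008.
\bibitem[KW92]{KW92} J. Kuczy\'nski and H. Wo\'zniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. \emph{SIAM J. Matrix Anal. Appl.}, 1992.
\bibitem[MMMW21]{MMMW21} R. Meyer, C. Musco, C. Musco and D. Woodruff. Hutch++: optimal stochastic trace estimation. \emph{SOSA}, 2021.
\bibitem[Nem04]{Nem04} A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. \emph{SIAM J. Optim.}, 2004.
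\bibitem[NJLS09]{NJLS09} A. Nemirovski, A. Juditsky, G. Lan and A. Shapiro. Robust stochastic approximation approach to stochastic programming. \emph{SIAM J. Optim.}, 2009.
\bibitem[OSV12]{OSV12} L. Orecchia, S. Sachdeva and N. Vishnoi. Approximating the exponential, the Lanczos method and an $\tO(m)$-time spectral algorithm for balanced separator. \emph{STOC}, 2012.
\bibitem[RS13]{RS13} A. Rakhlin and K. Sridharan. Optimization, learning, and games with predictable sequences. \emph{NeurIPS}, 2013.
\bibitem[SSV75]{SSV75} E. Saff, A. Sch\"onhage and R. Varga. Geometric convergence to $e^{-z}$ by rational functions with real poles. \emph{Numer. Math.}, 1975.
\bibitem[ST14]{ST14} D. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 2014.
\bibitem[Tro15]{Tro15} J. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.}, 2015.
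\bibitem[WZZ22]{WZZ22} D. Woodruff, F. Zhang and Q. Zhang. Optimal query complexities for dynamic trace estimation. \emph{NeurIPS}, 2022.
\end{thebibliography}
\end{document}
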